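\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\BE}{\mathbb E}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CT}{\mathcal T}
\newcommand{\CF}{\mathcal F}
\newcommand{\CW}{\mathcal W}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\jsr}{jsr}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\title[The virtual homological spectral radius]{A formula for the virtual homological spectral radius}
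\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a pseudo-Anosov mapping class of a closed surface, or an atoroidal automorphism of a free group, and let $\sigma(f)$ be the supremum of the spectral radii of $f$ on the first homology of finite covers. We determine $\sigma(f)$: it is the exponential growth rate of the Fox derivatives of $f^n$ in the full group $C^*$-algebra. In particular $\sigma(f)$ is computable, and finite covers detect as much growth as all unitary local systems together. This follows from a spectral radius formula for the finite quotients of cubulated hyperbolic groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed orientable surface of genus at least $2$, or a finite rose, and let $F=\pi_1(\Sigma)$. An automorphism $f$ of $F$ preserves each characteristic subgroup $F'$ of finite index, and so it acts on the first homology of the corresponding cover $\Sigma'$. These actions are the \emph{homological representations} of $f$. Writing $\rho$ for the spectral radius, set
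\[
\sigma(f)=\sup_{\Sigma'}\ \rho\big(f_*\colon H_1(\Sigma';\BR)\to H_1(\Sigma';\BR)\big).
\]
This is the \emph{virtual homological spectral radius} of $f$. It depends only on the outer class of $f$. By transfer, allowing all lifts of $f$ to all finite covers gives the same number.

McMullen \cite{McM} studied $\sigma(f)$ for a pseudo-Anosov mapping class with dilatation $\lambda$. He proved that $\sigma(f)<\lambda$ as soon as the invariant foliations have a singularity with an odd number of prongs, and he asked whether $\sigma(f)>1$. Koberda \cite{Kob} and Sun \cite{Sun} made progress on this problem, and it was solved by Hadari and by Liu.

\begin{theorem}[Hadari \cite{Had}, Liu \cite{Liu}]\label{known}
If $f$ is a pseudo-Anosov mapping class or a fully irreducible automorphism of a free group, then $\sigma(f)>1$.
\end{theorem}

Thus $\sigma(f)$ is typically a new invariant, lying strictly between $1$ and $\lambda$. The theorems above do not identify it.

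\begin{question}\label{question}
What is the number $\sigma(f)$? Can it be computed?
\end{question}

We answer this question for closed surfaces and for atoroidal automorphisms of free groups, that is, those without nontrivial periodic conjugacy classes. Give $\Sigma$ its standard cell structure, with one vertex and with edges $x_1,\dots,x_N$. Define the norm of a class in $H_1(\Sigma';\BR)$ to be the least $\ell^2$ norm of a cellular cycle representing it. Let $\|f\|$ be the supremum, over all $\Sigma'$, of the operator norm of $f_*$ on $H_1(\Sigma';\BR)$. This number is finite, and $\|fg\|\le\|f\|\,\|g\|$.

\begin{theorem}\label{theorem1}
Let $f$ be a pseudo-Anosov mapping class of a closed surface, or an atoroidal automorphism of a free group. Then
\[
\sigma(f)=\lim_{n\to\infty}\|f^n\|^{1/n}.
\]
\end{theorem}

On the right hand side the cover may depend on $n$, and it has to be good for $n$ iterations only. The theorem says that a single cover does almost as well for all time. For surfaces one may use the Hodge norm instead, since the two norms are comparable uniformly over all covers. Then $\log\|f\|$ measures the largest distance by which $f$ moves the Jacobian of a finite cover in Siegel space. This displacement is the upper bound used in \cite{McM}, and Theorem \ref{theorem1} shows that it is asymptotically exact.

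The right hand side can be evaluated without looking at covers. Choose words representing the elements $f(x_i)$, and let $J_n\in M_N(\BZ[F])$ be the matrix of Fox derivatives $\partial f^n(x_i)/\partial x_j$ of the $n$-fold substitution. Let
\[
G=\langle F,t\mid t^{-1}xt=f(x)\text{ for }x\in F\rangle
\]
be the fundamental group of the mapping torus. We call $A_f=tJ_1\in M_N(\BZ[G])$ the \emph{Magnus matrix} of $f$. The full $C^*$-norm $\|a\|_{C^*(F)}$ of $a\in\BZ[F]$ is the supremum of its operator norms in all unitary representations of $F$.

\begin{theorem}\label{theorem2}
Let $f$ be as in Theorem \ref{theorem1}.
\begin{enumerate}
\item We have
\[
\sigma(f)=\lim_{n\to\infty}\ \max_{i,j}\left\|\frac{\partial f^n(x_i)}{\partial x_j}\right\|_{C^*(F)}^{1/n}.
\]
\item $\sigma(f)$ is the maximum of $\rho(u(A_f))$ over all unitary representations $u$ of $G$, of finite or infinite dimension.
\item There is an algorithm that, given $f$ and a rational $\epsilon>0$, computes $\sigma(f)$ to within $\epsilon$.
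\end{enumerate}
\end{theorem}

Part (1) is the analogue for $\sigma(f)$ of the description of $\lambda$ as the growth rate of word length. It also contains Theorem \ref{known} for these $f$. Indeed, the $i$-th row of $J_n$ is an integral chain joining $1$ to $f^n(x_i)$ in the Cayley graph, so its $\ell^2$ norm is at least $|f^n(x_i)|^{1/2}$, and the regular representation gives $\sigma(f)\ge\lambda^{1/2}$. Part (2) says that no unitary twisting produces an eigenvalue larger than those which finite covers approach.

Both theorems come from the following statement, which occupies most of the paper. If $A\in M_N(\BR[G])$ and $K<G$ has finite index, we write $A_K$ for the operator induced by $A$ on $\ell^2(K\backslash G)^N$.

\begin{theorem}\label{theorem3}
Let $G$ be a torsion-free hyperbolic group acting properly and cocompactly on a \textup{CAT(0)} cube complex. Let $\phi\colon G\to\BZ$ be a surjective homomorphism, and let $A\in M_N(\BR[G])$ have entries supported in $\phi^{-1}(1)$. Then
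\[
\sup_K\ \lim_{n\to\infty}\|A_K^n\|^{1/n}=\lim_{n\to\infty}\ \sup_K\|A_K^n\|^{1/n},
\]
where $K$ ranges over the finite index subgroups of $G$.
\end{theorem}

\begin{remark}
Our theorems include every fully irreducible automorphism that is not induced by a homeomorphism of a surface with boundary. They do not include surfaces with boundary, whose mapping tori have subgroups $\BZ^2$. We also do not decide when the supremum defining $\sigma(f)$ is attained.
\end{remark}

\subsection{Strategy and organization of the proof}
The difficulty is that the matrices $A_K$ are far from normal and have unbounded size. A large norm of $A_K^n$ says nothing about the eigenvalues of $A_K$. We therefore cut pieces of time length $n$ out of different covers and assemble them into a new cover.

Section \ref{magnus} relates the Magnus matrix to homology and collects some facts about matrices. In Section \ref{transition} we regard $A$ as a weighted directed graph. We mark its paths, once every $n$ steps, by local data that we call \emph{necks}. We then write the marked version of $A^n$ as a linear combination of \emph{cut} operators, with total mass polynomial in $n$. In Section \ref{closing} we show that a periodic sequence of cut operators is carried by a quasiconvex tree, and that its traces are Fourier coefficients of traces in a finite cover. In Section \ref{proofs} we compress the cut operators to matrices of a fixed size and apply the Berger--Wang theorem. The total loss is polynomial in $n$, so it disappears on taking $n$-th roots.

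Several ideas come from earlier work. Reading an extremal subgraph of the transition graph off the trace of a Magnus matrix is due to Hadari \cite{Had}. Liu \cite{Liu} used quasiconvex subgroups and their separability to produce such subgraphs in finite covers. Cutting along random hyperplanes is the usual construction of positive definite kernels on cube complexes, and our forest lemma is a combination theorem in the style of Gitik \cite{Git} and Baker--Cooper \cite{BC}. The use of Markov's inequality resembles the polynomial method of \cite{CGTV}.

\section{The Magnus matrix and its finite specializations}\label{magnus}

\subsection{The Magnus matrix and homology}
For $A\in M_N(\BR[G])$ put
\[
\sigma(A)=\sup_K\rho(A_K),\qquad \tau(A)=\lim_{n\to\infty}\sup_K\|A_K^n\|^{1/n}.
\]
The limit exists by submultiplicativity, and $\sigma(A)\le\tau(A)$. Theorem \ref{theorem3} asserts the opposite inequality.

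Throughout, operators act on the right, and we identify functions on a quotient by $K$ with $K$-invariant functions. If $K'<K$, then $A_K$ is a restriction of $A_{K'}$. Hence both suprema can be taken over any cofinal family of subgroups.

\begin{lemma}\label{dictionary}
For every automorphism $f$ of $F$ we have $\sigma(A_f)=\sigma(f)$ and
\[
\sigma(f)^n\le\|f^n\|\le\sup_K\|(A_f)_K^n\|=\|J_n\|_{C^*(F)}.
\]
\end{lemma}

\begin{proof}
Let $F'$ be characteristic of finite index, and let $f^m$ act trivially on $F/F'$. The subgroups $K=\langle F',t^m\rangle$ are normal and cofinal in $G$. Right multiplication by $A_f$ sends the edge $t^kg\,e_i$ to $t^{k+1}f(g)\sum_j(J_1)_{ij}e_j$. So $(A_f)_K$ is the tensor product of a cyclic shift with the chain map induced by $f$ on $C_1(\Sigma';\BR)$.

The maps induced on $C_0$ and $C_2$ are signed permutations. Hence the eigenvalues on $C_1$ are those on $H_1$ together with some roots of unity. This gives $\sigma(A_f)=\sigma(f)$. The norm on $H_1$ is a subquotient of the norm on $C_1$, which gives the two inequalities.

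The chain rule gives $A_f^n=t^nJ_n$. Therefore $\|(A_f)_K^n\|$ is the norm of $J_n$ in the regular representation of $F/F'$. Lubotzky and Shalom \cite{LS} proved that for free groups and surface groups the representations with finite image are dense in the unitary dual. So the supremum of these norms is the full $C^*$-norm.
\end{proof}

\subsection{Facts about matrices}
We will often use that if $|\Tr B^\ell|\le Cb^\ell$ for all $\ell\geq1$, then $\rho(B)\le b$.

For a bounded set $\CM$ of square matrices of one size, the \emph{joint spectral radius} is
\[
\jsr(\CM)=\lim_{m\to\infty}\ \sup_{M_i\in\CM}\|M_1\cdots M_m\|^{1/m}.
\]
It does not change if we replace $\CM$ by the convex hull of $\CM\cup-\CM$. We need two classical theorems.

\begin{theorem}[Berger--Wang \cite{BW}]\label{bw}
For every bounded set $\CM$ as above,
\[
\jsr(\CM)=\limsup_{m\to\infty}\ \sup_{M_i\in\CM}\rho(M_1\cdots M_m)^{1/m}.
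\]
\end{theorem}

\begin{theorem}[Grothendieck; see \cite{Pis}]\label{groth}
Let $(x_i)$ and $(y_j)$ be finite families in the unit ball of a real Hilbert space. There are random variables $\xi_i,\eta_j\in\{\pm1\}$ with $\langle x_i,y_j\rangle=2\,\BE[\xi_i\eta_j]$ for all $i,j$.
\end{theorem}

\begin{lemma}\textup{(The extrapolation lemma)}\label{markov}
For every integer $E\ge1$ there is a signed measure $\mu$ on $[0,1-1/(4E^2)]$, of total variation at most $2$, such that $\int x^e\,d\mu(x)=1$ for $e=0,\dots,E$.
\end{lemma}

\begin{proof}
Let $p$ be a real polynomial of degree at most $E$. Markov's inequality gives $\max_{[0,1]}|p'|\le2E^2\max_{[0,1]}|p|$. Hence $\max_{[0,1]}|p|$ is at most twice the maximum of $|p|$ on the smaller interval. Extend the functional $p\mapsto p(1)$ by the Hahn--Banach theorem.
\end{proof}

\section{The transition graph and its necks}\label{transition}

From now until the proof of Theorem \ref{theorem3} is complete, $G,\phi,A$ are as in that theorem, and $\sigma=\sigma(A)$, $\tau=\tau(A)$.

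\subsection{The cube complex}
Let $X$ be the vertex set of the cube complex, with the combinatorial metric $d$. Identify $G$ with one of its orbits in $X$. The Gromov product $(x|y)_p$ is the number of hyperplanes separating $p$ from both $x$ and $y$. It is also the distance from $p$ to the union of the geodesics from $x$ to $y$. Fix $\delta$ such that $(x|y)_p\ge\min\{(x|z)_p,(z|y)_p\}-\delta$ for all $p,x,y,z$. Then
\begin{equation}\label{stable}
(x|y)_p\le t\ \text{ and }\ d(x,p)>d(x,x')+t+\delta\quad\Longrightarrow\quad(x'|y)_p\le t+\delta .
\end{equation}

\begin{lemma}\textup{(The chain lemma)}\label{chain}
Let $D>2t+3\delta$. Suppose $(x_{i-1}|x_{i+1})_{x_i}\le t$ for $0<i<k$, and $d(x_i,x_{i+1})\ge D$ for $0<i<k-1$. Then $(x_0|x_k)_{x_i}\le t+2\delta$ for $0<i<k$. If the first and last steps also have length at least $D$, then $d(x_0,x_k)\ge D$.
\end{lemma}

\begin{proof}
We show by induction that $(x_0|x_{i+1})_{x_i}\le t+\delta$. The bound at $i-1$ gives $(x_0|x_{i-1})_{x_i}\ge D-t-\delta>t+\delta$, and hyperbolicity then gives the bound at $i$. By symmetry, $(x_{i+1}|x_k)_{x_i}\ge D-t-\delta>t+2\delta$ for $0<i<k-1$. A further use of hyperbolicity proves the first claim. For the second, note that $d(x_0,x_{i+1})\ge d(x_0,x_i)+D-2(t+\delta)$.
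\end{proof}

\begin{definition}
A \emph{barrier} is a triple of half-spaces $(U^-,U,U^+)$ with $U^-\subset X\setminus U$ and $U^+\subset U$, such that $U^-$ and $U$ have disjoint limit sets in $\partial X$, and so do $U^+$ and $X\setminus U$.
\end{definition}

\begin{lemma}\label{barrier}
There is $\ell_0$ such that whenever $d(a,b)\ge\ell_0$, there is a barrier with $a\in U^-$ and $b\in U^+$.
\end{lemma}

\begin{proof}
The number of hyperplanes accumulating at a given boundary point is bounded by some constant $m$. Indeed, each of their carriers contains a geodesic ray to that point, and any finite set of these rays passes through a common ball of uniform radius.

The complex has finite dimension. So if $d(a,b)$ is large, Ramsey's theorem gives distinct half-spaces $U_0\supset\dots\supset U_{2m}$ that contain $b$ but not $a$. Take $(X\setminus U_0,U_m,U_{2m})$. A common limit point of $X\setminus U_0$ and $U_m$ would be a limit point of the $m+1$ hyperplanes bounding $U_0,\dots,U_m$. The other pair is handled in the same way.
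\end{proof}

By Agol \cite{Agol} and Haglund--Wise \cite{HW}, every quasiconvex subgroup of $G$ is an intersection of finite index subgroups. In particular $G$ is residually finite. We use separability in the following form.

\begin{lemma}\label{separate}
Let $H<G$ be quasiconvex, and let $Y\subset X$ be a finite union of $H$-orbits. For every $\Delta$ there is a finite index subgroup $K>H$ such that $d(Y,kY)>\Delta$ for all $k\in K\setminus H$.
\end{lemma}

\begin{proof}
The elements $g$ with $d(Y,gY)\le\Delta$ form finitely many double cosets $HgH$. Choose $K>H$ missing a representative of each of them other than $H$.
\end{proof}

\subsection{The transition graph}
The \emph{transition graph} of $A$ has vertex set $V=G\times\{1,\dots,N\}$. It has an edge from $(g,i)$ to $(gx,j)$ whenever the coefficient of $x$ in $A_{ij}$ is nonzero, and that coefficient is the weight of the edge. The group $G$ acts freely on the left. We write $A^n(v,v')$ for the sum, over directed paths of length $n$ from $v$ to $v'$, of the product of the edge weights.

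The vertex $(g,i)$ has \emph{height} $\phi(g)$, and we place it at $g\in X$ when measuring distances. Every edge raises the height by one. We always parametrize a directed path $\gamma$ by height.

Since $\phi$ is Lipschitz, directed paths are uniform quasi-geodesics. By the Morse lemma there are a constant $C_0$ and an increasing function $\beta$ with the following properties.
\begin{enumerate}
\item[(P1)] $(\gamma(i)|\gamma(k))_{\gamma(j)}\le C_0$ whenever $i\le j\le k$.
\item[(P2)] If $c\in G$ and $(\gamma(i)|\gamma(k))_c\le t$ with $i\le k$, then $\phi(c)$ is within $\beta(t)$ of the interval $[i,k]$. Moreover $d(c,\gamma(\phi(c)))\le\beta(t)$, provided that $\gamma$ is defined at height $\phi(c)$.
\end{enumerate}

\subsection{Necks}
Put $r_0=\beta(C_0+6\delta)$. Fix an integer $R\ge2r_0+C_0+\delta+1$ with $2R-2C_0\ge\ell_0$. For $c\in G$, let $B(c)$ be the convex hull of the ball of radius $R$ about $c$. It is a finite set. Let $\CW(c)$ be the set of hyperplanes crossing it, and let $w=|\CW(c)|$. Let $R'$ bound both the diameter of $B(c)$ and the lengths of the edges of the transition graph.

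Let $\pi_c\colon X\to B(c)$ be the nearest point projection. The vertex $\pi_cx$ is the unique vertex of $B(c)$ that is not separated from $x$ by a hyperplane of $\CW(c)$. If $d(p,c)\le2r_0$, then
\begin{equation}\label{gate}
(x|y)_p\le C_0\iff(\pi_cx|\pi_cy)_p\le C_0 .
\end{equation}
To see this, note that the product on the right counts the hyperplanes of $\CW(c)$ separating $p$ from both $x$ and $y$. If $(x|y)_p>C_0$, then the first $C_0+1$ edges of a geodesic from $p$ to the median of $p,x,y$ lie in $B(c)$.

Let $n$ be a positive integer, and put $G_n=\phi^{-1}(n\BZ)$.

\begin{definition}
A \emph{neck} is a triple $\nu=(c,a,b)$ with $c\in G_n$ and $a,b\in B(c)$, such that
\[
(a|b)_c\le C_0,\qquad d(a,c)\ge R,\qquad d(b,c)\ge R.
\]
Its \emph{center} is $c$ and its \emph{height} is $\phi(c)$. A \emph{strand} of $\nu$ is a vertex $v\in V$ of height $\phi(c)$ with $d(v,c)\le r_0$. A \emph{state} is a pair $(\nu,v)$ consisting of a neck and one of its strands.
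\end{definition}

One should think of $a$ and $b$ as recording where a path through $c$ comes from and where it is going. When measuring distances we place a neck at its center. The group $G_n$ acts freely on necks. The set $\CN$ of necks with center $1$, and the set $S$ of their strands, are finite and do not depend on $n$. Put $s=|S|$.

A neck satisfies $d(a,b)\ge\ell_0$. Choose equivariantly, for each neck $\nu$, a barrier $(U_\nu^-,U_\nu,U_\nu^+)$ with $a\in U_\nu^-$ and $b\in U_\nu^+$. Its three hyperplanes belong to $\CW(c)$. As $\CN$ is finite, there is $C_1\ge C_0+6\delta$ such that
\begin{equation}\label{angle}
(x|y)_c\le C_1
\end{equation}
whenever $x$ and $y$ are within $R'$ of $U_\nu^-$ and $U_\nu$ respectively, or within $R'$ of $U_\nu^+$ and $X\setminus U_\nu$ respectively. Finally put
\[
r_1=\beta(C_1+2\delta),\qquad r_2=\beta(C_1+2\delta+2r_1),\qquad D=10(R'+C_1+\delta+r_1+r_2).
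\]
None of these constants depends on $n$. \emph{We assume from now on that $n$ is large in terms of them.}

\subsection{The marking lemma}
Call necks $\nu=(c,a,b)$ and $\nu'=(c',a',b')$ \emph{compatible} if $\pi_cb'=b$ and $\pi_{c'}a=a'$. Define a $G_n$-invariant kernel on states by
\[
T\big((\nu,v),(\nu',v')\big)=\begin{cases}A^n(v,v')&\text{if $\nu$ and $\nu'$ are compatible,}\\0&\text{otherwise.}\end{cases}
\]
Let $W$ be the diagonal operator that multiplies the state $(\nu,v)$ by $1/m(\nu)$, where
\[
m(\nu)=\#\{p\in G:\ \phi(p)=\phi(c),\ d(p,c)\le2r_0,\ (a|b)_p\le C_0\}\ge1 .
\]

\begin{lemma}\textup{(The marking lemma)}\label{marking}
Let $K$ range over the finite index normal subgroups of $G$ that are contained in $G_n$. Then
\[
\liminf_{k\to\infty}\ \sup_K\|(TW)_K^k\|^{1/k}\ge\tau^n .
\]
\end{lemma}

\begin{proof}
For $\nu=(c,a,b)$ and $x,y\in V$ with heights in $n\BZ$, define
\[
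I\big(x,(\nu,v)\big)=\frac{A^n(x,v)}{m(\nu)}\,\mathbf 1[a=\pi_cx],\qquad
O\big((\nu,v),y\big)=A^n(v,y)\,\mathbf 1[b=\pi_cy].
\]
We claim that $A^{(k+1)n}=I(TW)^{k-1}O$ on vertices with heights in $n\BZ$. This proves the lemma. Indeed, $I_K$ and $O_K$ are bounded independently of $K$. Also $A_K^{(k+1)n}$ has the same norm on each residue class of heights modulo $n$, because $G/K$ permutes these classes transitively.

Fix a directed path $\gamma$ from $x=\gamma(0)$ to $y=\gamma((k+1)n)$. On the right hand side, $\gamma$ is counted with weight $\prod_j1/m(\nu_j)$ for each sequence of necks $\nu_j=(c_j,a_j,b_j)$, $1\le j\le k$, with the following properties: $\gamma(jn)$ is a strand of $\nu_j$, consecutive necks are compatible, $a_1=\pi_{c_1}x$, and $b_k=\pi_{c_k}y$. We must show that these weights add up to $1$.

Let $c$ and $c'$ be within $r_0$ of $\gamma(jn)$ and $\gamma((j+1)n)$ respectively. Then
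\[
\pi_c\pi_{c'}y=\pi_cy .
\]
Otherwise some hyperplane of $\CW(c)$ separates $y$ from $B(c')$. Pick $p\in B(c)$ on the same side as $y$. Since $n$ is large, (P1) and \eqref{stable} give $(p|y)_{c'}\le C_0+\delta+r_0\le R$. So some geodesic from $p$ to $y$ meets $B(c')$, contradicting the convexity of half-spaces. In the same way $\pi_{c'}\pi_cx=\pi_{c'}x$.

It follows by induction that the compatibility and end conditions hold exactly when $a_j=\pi_{c_j}x$ and $b_j=\pi_{c_j}y$ for all $j$. These points are at distance at least $R$ from $c_j$, because $x$ and $y$ are. By \eqref{gate}, such a triple is a neck exactly when $c_j$ belongs to
\[
Z_j=\{c\in G:\ \phi(c)=jn,\ (x|y)_c\le C_0\}.
\]
The set $Z_j$ is nonempty by (P1), and it lies within $r_0$ of $\gamma(jn)$ by (P2). Using \eqref{gate} again, $m(\nu_j)=|Z_j|$. So the total weight is $\prod_j|Z_j|/|Z_j|=1$.
\end{proof}

\subsection{The cutting lemma}

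\begin{definition}\label{cut}
Let $K<G_n$ have finite index. A \emph{$K$-invariant cut} $\omega$ consists of two disjoint $K$-invariant sets of necks, the \emph{entrances} and the \emph{exits}, and two $K$-invariant sets of hyperplanes $\Omega^+$ and $\Omega^-$, such that:
\begin{enumerate}
\item any two distinct necks among the entrances and exits are at distance at least $D$;
\item $\CW(c)\subset\Omega^+$ if $c$ is the center of an entrance, and $\CW(c)\subset\Omega^-$ if $c$ is the center of an exit.
\end{enumerate}
Two of these necks $(c,a,b)$ and $(c',a',b')$ are in the same \emph{cell} if no hyperplane of $\Omega^+$ separates $b$ from $b'$ and no hyperplane of $\Omega^-$ separates $a$ from $a'$. The \emph{cut operator} is
\[
T^\omega\big((\nu,v),(\nu',v')\big)=\begin{cases}A^n(v,v')&\text{if $\nu$ is an entrance and $\nu'$ an exit of one cell,}\\0&\text{otherwise.}\end{cases}
\]
\end{definition}

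\begin{lemma}\textup{(The cutting lemma)}\label{cutting}
There is a constant $C$, independent of $n$, such that $T$ is a finite linear combination $\sum_\omega\lambda_\omega T^\omega$ of cut operators with $\sum_\omega|\lambda_\omega|\le Cn^{4w}$.
\end{lemma}

\begin{proof}
Choose a finite index normal subgroup $K_*$ whose nontrivial elements move each point of $G$ by at least $D$. Call the orbits of $K_*\cap G_{2n}$ on necks \emph{colors}. There are at most $2|\CN|\,[G:K_*]$ colors. Call an ordered pair of colors \emph{admissible} if their heights differ modulo $2n$. Since $n$ is large, the union of an admissible pair satisfies condition (1) of Definition \ref{cut}.

Consider states $(\nu,v)$ and $(\nu',v')$ with $A^n(v,v')\neq0$, and write $\nu=(c,a,b)$ and $\nu'=(c',a',b')$. Their colors form an admissible pair. There is an integer $E=O(n)$, valid for all such states, such that
\[
e:=d(a,a')+d(b,b')\le E
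\]
and such that every hyperplane which crosses $B(c)$ or $B(c')$, or separates two of $a,b,a',b'$, passes within $E$ of $c$. Apply Lemma \ref{separate} to the hyperplane stabilizers and take normal cores. We get a finite index subgroup $K<K_*\cap G_{2n}$ such that distinct hyperplanes passing within $E$ of one point lie in distinct $K$-orbits.

Fix $x\in[0,1)$ and an admissible pair of colors, and construct a random $K$-invariant cut as follows. Put each $K$-orbit of hyperplanes in $\Omega^+$ with probability $1-x$, independently. Choose $\Omega^-$ independently in the same way. The entrances are the necks of the first color with $\CW(c)\subset\Omega^+$, and the exits are the necks of the second color with $\CW(c)\subset\Omega^-$.

Suppose $\nu$ and $\nu'$ have these two colors. If they are not compatible, then a hyperplane of $\CW(c)$ separates $b$ from $b'$, or a hyperplane of $\CW(c')$ separates $a$ from $a'$. So they are never an entrance and an exit of one cell. If they are compatible, this happens with probability exactly $(1-x)^{2w}x^e$.

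Now sum $\BE[T^\omega]$ over the admissible pairs, divide by $(1-x)^{2w}$, and integrate against the measure of Lemma \ref{markov}. The result is $T$. The total mass of the coefficients is at most $2(4E^2)^{2w}$ times the number of admissible pairs.
\end{proof}

\section{Closing up cuts}\label{closing}

A \emph{signed cut operator} is a product $\varepsilon T^\omega$, where $\varepsilon$ is a function from necks to $\{\pm1\}$, acting diagonally on states. This section proves the following proposition.

\begin{prop}\textup{(The closing lemma)}\label{close}
Let $K<G_n$ have finite index, and let $\varepsilon_iT^{\omega_i}$, for $i\in\BZ/p\BZ$, be signed cut operators with $\varepsilon_i$ and $\omega_i$ invariant under $K$. Then, on $K$-invariant functions,
\[
\rho\big(\varepsilon_0T^{\omega_0}\cdots\varepsilon_{p-1}T^{\omega_{p-1}}\big)\le\sigma^{np}.
\]
\end{prop}

By squaring the product we may assume that $p\ge2$.

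\subsection{The forest of cells and walls}
A \emph{node} is a pair $z=(\nu,i)$, where $\nu$ is an exit of $\omega_{i-1}$ and an entrance of $\omega_i$. It inherits a center, a height, strands and a barrier $(U_z^-,U_z,U_z^+)$ from $\nu$. Its sign is $\varepsilon(z)=\varepsilon_i(\nu)$. We group nodes into two kinds of \emph{pieces}.
\begin{itemize}
\item Each cell of $\omega_i$ gives a \emph{cell piece}, labelled by $i$. It consists of the nodes $(\nu,i)$ with $\nu$ an entrance of that cell and the nodes $(\nu,i+1)$ with $\nu$ an exit of that cell. It is the \emph{future piece} of the former and the \emph{past piece} of the latter.
\item The \emph{wall piece} of a node $z$ is its orbit under $\Stab_K(U_z)$. All nodes of a wall piece $P$ have the same half-space $U_P$ and the same sign $\varepsilon_P$.
\end{itemize}
Each node lies in exactly three pieces: its past piece, its future piece and its wall piece. Distinct nodes of one piece are at distance at least $D$. The \emph{incidence graph} joins each node to its three pieces. The group $K$ acts on it, with finitely many orbits of nodes.

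Removing a node $z$ from a tree in this graph leaves three components. We call those containing its past and future pieces the \emph{past branch} and the \emph{future branch} at $z$.

\begin{lemma}\textup{(The forest lemma)}\label{forest}
\begin{enumerate}
\item The incidence graph is a forest, and distinct nodes of one component are at distance at least $D$. If $z$ lies on the path between nodes $z'$ and $z''$, then $(z'|z'')_z\le C_1+2\delta$. If that path contains no wall piece, then $(z'|z'')_z\le C_0+4\delta$.
\item A point within $r_1$ of a node in the future branch at $z$ lies in $U_z$. A point within $r_1$ of a node in the past branch at $z$ lies outside $U_z$.
\item The stabilizer in $K$ of a component is quasiconvex, and it has finitely many orbits on the nodes of that component.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ have neck $(c,a,b)$. Let $z'$ and $z''$ be other nodes of its past and future pieces, with necks $(c',a',b')$ and $(c'',a'',b'')$. By the definition of a cut, $\pi_ca'=a$ and $\pi_cb''=b$. So $(a'|b'')_c\le C_0$ by \eqref{gate}, and two applications of \eqref{stable} give $(z'|z'')_z\le C_0+2\delta$.

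We also get $a'\in U_z^-$ and $b''\in U_z^+$. Thus $z'$ is within $R'$ of $U_z^-$, and $z''$ is within $R'$ of $U_z^+$. Every node of the wall piece of $z$ is within $R'$ of both $U_z$ and its complement. By \eqref{angle}, two nodes taken from different pieces at $z$ therefore have Gromov product at most $C_1$ at $z$. Part (1) follows by applying the chain lemma to non-backtracking paths in the incidence graph.

For (2), let $y$ be within $r_1$ of a node $z_*$ in the past branch at $z$. Let $z'$ be the first node after $z$ on the path to $z_*$. By (1), $(z'|z_*)_z\ge D-C_1-2\delta$, and hence $(z'|y)_z>C_1$. Since $z'$ is within $R'$ of $U_z^-$, \eqref{angle} shows that $y\notin U_z$. The future branch is symmetric.

For (3), recall that $K$ has finitely many orbits of nodes. So the stabilizer of any piece or component has finitely many orbits on the nodes in it.

The stabilizer of a wall piece has finite index in a hyperplane stabilizer, so it is quasiconvex. Each of the sets $\Omega^\pm$ of a cut partitions $X$ into convex subsets. These partitions are $K$-invariant, so the stabilizer of each part acts cocompactly on that part and is quasiconvex. The stabilizer of a cell is the intersection of two such subgroups, so it is quasiconvex too. As there are finitely many orbits of pieces, the sets of centers of the pieces are uniformly quasiconvex.

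By (1), a geodesic between two nodes of a component passes uniformly close to all the intermediate nodes. It therefore stays uniformly close to the union of the geodesics joining consecutive nodes. Hence the set of centers of the component is quasiconvex, and (3) follows.
\end{proof}

Define a kernel $\mathbf T$ on pairs consisting of a node and one of its strands, by
\[
\mathbf T\big((z,v),(z',v')\big)=\varepsilon(z)A^n(v,v')
\]
if the future piece of $z$ is the past piece of $z'$, and by $0$ otherwise. If $\Pi$ is the product in Proposition \ref{close}, then counting closed paths gives $\Tr\mathbf T_K^{p\ell}=p\Tr\Pi^\ell$. Also $\mathbf T_K$ is a direct sum over the $K$-orbits of components of the forest.

So fix a component $\CT$, with stabilizer $H<K$, and let $\mathbf T_H$ be the corresponding summand. It suffices to prove
\begin{equation}\label{goal}
\rho(\mathbf T_H)\le\sigma^n .
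\end{equation}

\subsection{Twisting along the walls}
The stabilizer of a wall piece $P$ acts cocompactly on the hyperplane bounding $U_P$. So there is $r_3$ such that, for every $P$, the carrier of this hyperplane is within $r_3$ of the nodes of $P$. Put
\[
\Delta=2\big(r_1+r_3+(n+1)R'\big)+D .
\]
By Lemmas \ref{separate} and \ref{forest}, there is a finite index subgroup $K'$ with $H<K'<K$ such that nodes in distinct components of the forest $\CF=K'\CT$ are more than $\Delta$ apart. Note that $K'\backslash\CF=H\backslash\CT$.

For a wall piece $P$ of $\CF$, put $\chi_P(v,v')=\mathbf 1_{U_P}(v')-\mathbf 1_{U_P}(v)$. For given $v$ and $v'$, only finitely many of these numbers are nonzero. For $|\zeta|=1$, let $A(\zeta)$ be the operator on $K'\backslash V$ obtained from $A$ by multiplying the weight of each edge $v\to v'$ by
\begin{equation}\label{twist}
\prod_P(\varepsilon_P\zeta)^{\chi_P(v,v')}.
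\end{equation}
This expression is a $K'$-invariant multiplicative cocycle in $(v,v')$. Its value at $(v,gv)$ is independent of $v$ and defines a character of $K'$.

If $\zeta$ is a root of unity, this character has a kernel $K''$ of finite index, and $A(\zeta)$ is conjugate to a summand of $A_{K''}$. Hence $\rho(A(\zeta))\le\sigma$. By continuity this holds for all $|\zeta|=1$.

Let $t_\ell(\zeta)$ be the trace of $A(\zeta)^{\ell n}$ on the vertices with heights in $n\BZ$. It is a Laurent polynomial in $\zeta$. Its values on the unit circle, and therefore its coefficients, are bounded by $N[G:K']\sigma^{\ell n}$. So the next lemma proves \eqref{goal}, and with it Proposition \ref{close}.

\begin{lemma}\textup{(The top coefficient lemma)}\label{top}
The coefficient of $\zeta^\ell$ in $t_\ell(\zeta)$ is $\Tr\mathbf T_H^\ell$.
\end{lemma}

\begin{proof}
The trace $t_\ell(\zeta)$ is a sum over closed paths of length $\ell n$ in $K'\backslash V$. Lift such a path to a bi-infinite directed path $\gamma$, with $g\gamma(i)=\gamma(i+\ell n)$ for some $g\in K'$.

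Say that a node of $\CF$ of height $jn$ is \emph{near} if it is within $r_1$ of $\gamma(jn)$. Distinct nodes of $\CF$ are at least $D$ apart, so there is at most one near node at each height. A \emph{track} is a sequence of nodes $(z_j)_{j\in\BZ}$ of $\CF$ such that $\gamma(jn)$ is a strand of $z_j$, and the future piece of $z_j$ is the past piece of $z_{j+1}$. The nodes of a track are near. So $\gamma$ has at most one track, and that track is $g$-invariant.

Thus $\Tr\mathbf T_H^\ell$ is the sum, over the closed paths that have a track, of the weight of the path times $\prod_{j=1}^\ell\varepsilon(z_j)$. We must show that the exponent of $\zeta$ attached to $\gamma$ by \eqref{twist} equals $\ell$ exactly when $\gamma$ has a track, and that the signs then agree.

Say that a wall piece $P$ of $\CF$ is \emph{crossed positively} if $\gamma(k\ell n)\in U_P$ for all $k\gg0$ and $\gamma(k\ell n)\notin U_P$ for all $k\ll0$. Define \emph{crossed negatively} in the opposite way. Evaluate \eqref{twist} at $(\gamma(0),g\gamma(0))$, and group the factors by $\langle g\rangle$-orbits. The exponents in each orbit telescope. An orbit of crossed pieces contributes $(\varepsilon_P\zeta)^{\pm1}$, according to the sign of the crossing, and every other orbit contributes $1$. Note that crossed pieces have infinite $\langle g\rangle$-orbits.

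\medskip
\emph{Step 1: there are at most $\ell$ orbits of crossed pieces.} For each crossed piece $P$, choose a height $i_P$ such that $\gamma(i_P)$ and $\gamma(i_P+1)$ are on opposite sides of $U_P$. Call $P$ \emph{solitary} if no other piece of its component is crossed. We assign integers to crossed pieces, equivariantly under $\langle g\rangle$, which acts on $\BZ$ by translation by $\ell$.

Suppose $P$ is not solitary, and let $P'$ be another crossed piece of its component. Let $z_1\in P,\ z_2,\dots,\ z_k\in P'$ be the nodes on the path from $P$ to $P'$. Here $k\ge2$, and the first and last steps pass through cell pieces. The point $\gamma(i_P)$ is within $R'$ of both $U_P$ and its complement, and similarly for $P'$. By \eqref{angle}, the chain lemma applies with $t=C_1$ to
\[
\gamma(i_P),\ z_1,\ \dots,\ z_k,\ \gamma(i_{P'}).
\]
By (P2), the node $z_1$ is near. Assign to $P$ an integer $j$ such that $P$ contains a near node of height $jn$.

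If $P$ is solitary, assign to it the two integers $\lfloor i_P/n\rfloor$ and $\lfloor i_P/n\rfloor+1$.

Whenever $j$ is assigned to $P$, the point $\gamma(jn)$ is within $\Delta/2$ of a node in the component of $P$. So pieces in different components receive different integers. Distinct pieces in one component also receive different integers, because there is at most one near node at each height. The assignment descends to an injection on $\langle g\rangle$-orbits, and $\BZ$ has $\ell$ orbits.

This proves Step 1. It also shows what happens when there are exactly $\ell$ orbits. Then no piece is solitary, there is a near node $z_j$ at every height $jn$, and the wall pieces $P_j$ of these nodes are distinct and crossed.

\medskip
\emph{Step 2: a path with a track has exponent $\ell$.} Let $(z_j)$ be a track. The nodes $z_k$ lie in the future branch at $z_j$ for $k>j$, and in the past branch for $k<j$. By Lemma \ref{forest}(2), the wall piece of $z_j$ is crossed positively. These pieces are distinct, since $\CF$ is a forest, so they form $\ell$ orbits. By Step 1 no other piece is crossed. The total twist is therefore $\zeta^\ell\prod_{j=1}^\ell\varepsilon(z_j)$.

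\medskip
\emph{Step 3: a path with exponent $\ell$ has a track.} Such a path has exactly $\ell$ orbits of crossed pieces, all crossed positively. Let $z_j$ and $P_j$ be as at the end of Step 1. The nodes $z_j$ and $z_{j+1}$ are less than $\Delta$ apart, so they lie in one component.

Suppose a node $z$ lies strictly between them. Lemma \ref{forest}(1) gives
\[
\big(\gamma(jn)\,\big|\,\gamma((j+1)n)\big)_z\le C_1+2\delta+2r_1 .
\]
By (P2), and since $n>r_2$, the node $z$ has height $jn$ or $(j+1)n$ and is within $r_2$ of the vertex of $\gamma$ at that height. It is then within $r_1+r_2<D$ of $z_j$ or $z_{j+1}$, which is impossible. So $z_j$ and $z_{j+1}$ share a piece. As $P_j\ne P_{j+1}$, it is a cell piece.

All the nodes $z_k$ with $k>j$ lie in the branch at $z_j$ that contains this piece. Since $P_j$ is crossed positively, Lemma \ref{forest}(2) shows that this is the future branch. In the same way, the piece shared by $z_{j-1}$ and $z_j$ is the past piece of $z_j$.

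It remains to check that $\gamma(jn)$ is a strand of $z_j$. The path through the nodes $z_j$ contains no wall piece, so $(z_{j-k}|z_{j+k})_{z_j}\le C_0+4\delta$. For large $k$, two applications of \eqref{stable} give
\[
\big(\gamma((j-k)n)\,\big|\,\gamma((j+k)n)\big)_{z_j}\le C_0+6\delta .
\]
By (P2), $d(z_j,\gamma(jn))\le r_0$. So $(z_j)$ is a track.
\end{proof}

\section{Proof of the theorems}\label{proofs}

\subsection{Lemmas}
Let $K<G_n$ be a finite index normal subgroup of $G$, and put $Q=G_n/K$. A $K$-invariant function on states is the same as a function on $Q\times\CN\times S$. We use the uniform probability measure on $Q$.

Let $\xi=(\xi^1,\dots,\xi^s)$ and $\eta=(\eta^1,\dots,\eta^s)$ be $K$-invariant real functions on necks. They define maps $\Xi$ and $\Theta$ between $K$-invariant functions on states and the fixed space $\BR^{\CN\times S\times\{1,\dots,s\}}$, by
\begin{align*}
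(u\,\Xi)(q\nu,qv)&=\sum_\alpha u(\nu,v,\alpha)\,\xi^\alpha(q\nu),\\
(h\,\Theta)(\nu,v,\alpha)&=\frac1{|Q|}\sum_{q\in Q}h(q\nu,qv)\,\eta^\alpha(q\nu),
\end{align*}
where $\nu\in\CN$ and $v\in S$. For a $K$-invariant kernel $T'$ on states, the \emph{compression} $\Xi T'\Theta$ is a square matrix of size $|\CN|s^2$. It does not change if $K$ is replaced by a smaller normal subgroup. Letting $K$ vary, we define three bounded sets of such matrices.
\begin{itemize}
\item $\CM_0$ consists of the compressions $\Xi T\Theta$ for which all the functions $q\mapsto\xi^\alpha(q\nu)$ and $q\mapsto\eta^\alpha(q\nu)$ lie in the unit ball of $L^2(Q)$.
\item $\CM_1$ consists of the compressions $\Xi T\Theta$ for which $\xi$ and $\eta$ take values in $\{\pm1\}$.
\item $\CM_2$ consists of the compressions $\Xi T^\omega\Theta$ for which $\xi$ and $\eta$ take values in $\{\pm1\}$ and $\omega$ is a $K$-invariant cut.
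\end{itemize}

\subsubsection{The compression lemma}

\begin{lemma}\label{compress}
We have $\tau^n\le2Cn^{4w}\jsr(\CM_2)$.
\end{lemma}

\begin{proof}
We first show that $\tau^n\le\jsr(\CM_0)$. Let $h_0$ be a $K$-invariant function on states, and put $h_j=h_0(TW)^j$. For each $j$ and each $\nu\in\CN$, the $s$ functions $q\mapsto h_j(q\nu,qv)$, for $v\in S$, span a subspace of $L^2(Q)$ of dimension at most $s$. Choose an orthonormal basis of it, padded with zeros, and write it as $q\mapsto e_j^\alpha(q\nu)$.

Let $u_j$ be the vector of coordinates of $h_j$ in these bases. Then $\|u_j\|=\|h_j\|$. Moreover $u_{j+1}=u_jM_j$, where $M_j\in\CM_0$ is the compression given by $\xi=e_j$ and $\eta(\nu)=e_{j+1}(\nu)/m(\nu)$. The marking lemma now gives $\tau^n\le\jsr(\CM_0)$.

Next we show that $\CM_0$ is contained in twice the convex hull of $\CM_1$. Given $\xi$ and $\eta$, attach to each neck $\mu$ the vectors $x_{\mu,\alpha}(q)=\xi^\alpha(q\mu)$ and $y_{\mu,\alpha}(q)=\eta^\alpha(q\mu)$ in $L^2(Q)$. They depend only on the $K$-orbit of $\mu$. Since $T$ is $G_n$-invariant, the entry of $\Xi T\Theta$ in position $((\nu,v,\alpha),(\nu',v',\alpha'))$ is
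\[
\sum_{g\in G_n}T\big((\nu,v),g(\nu',v')\big)\ \frac1{|Q|}\sum_{q\in Q}\xi^\alpha(q\nu)\,\eta^{\alpha'}(qg\nu').
\]
The inner average is $\langle x_{\nu,\alpha},y_{g\nu',\alpha'}\rangle$. This inner product is unchanged when both necks are translated by an element of $Q$. So the inner average also equals
\[
\frac1{|Q|}\sum_{q\in Q}\langle x_{q\nu,\alpha},\,y_{qg\nu',\alpha'}\rangle .
\]
Apply Theorem \ref{groth} to the finite families $x$ and $y$. It expresses $\Xi T\Theta$ as twice an average of elements of $\CM_1$.

Finally, by the cutting lemma, each element of $\CM_1$ lies in $Cn^{4w}$ times the convex hull of $\CM_2\cup-\CM_2$.
\end{proof}

\subsubsection{The periodic product lemma}

\begin{lemma}\label{periodic}
If $M_1,\dots,M_k\in\CM_2$, then $\rho(M_1\cdots M_k)\le(s\sigma^n)^k$.
\end{lemma}

\begin{proof}
Write $M_i=\Xi_iT^{\omega_i}\Theta_i$, using one subgroup $K$ for all $i$, and read indices modulo $k$. The product has the same nonzero eigenvalues as
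\[
T^{\omega_1}(\Theta_1\Xi_2)\,T^{\omega_2}(\Theta_2\Xi_3)\cdots T^{\omega_k}(\Theta_k\Xi_1).
\]
The operator $\Theta_i\Xi_{i+1}$ is $s$ times the average, over $\alpha\in\{1,\dots,s\}$ and $q\in Q$, of the operators
\[
(hP_{i,\alpha,q})(\nu,v)=\xi_{i+1}^\alpha(\nu)\,\eta_i^\alpha(q\nu)\,h(q\nu,qv).
\]
Each of these is a translation by an element of $Q$ composed with multiplication by a sign function on necks. So it suffices to show that $\rho(B)\le\sigma^{nk}$, where $B$ is the average of the products $T^{\omega_1}P_1\cdots T^{\omega_k}P_k$ and each $P_i$ ranges over the operators $P_{i,\alpha,q}$.

The power $B^\ell$ is an average of products of the same kind, with $k\ell$ cut operators. Conjugation by $Q$ preserves the set of $K$-invariant signed cut operators. Hence the $|Q|$-th power of such a product is conjugate to a product of $k\ell|Q|$ signed cut operators. By the closing lemma, each product in the average has spectral radius at most $\sigma^{nk\ell}$. Therefore
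\[
|\Tr B^\ell|\le|Q|\,|\CN|\,s\,\sigma^{nk\ell}
\]
for every $\ell$, and $\rho(B)\le\sigma^{nk}$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{theorem3}]
Lemma \ref{periodic} and the Berger--Wang theorem give $\jsr(\CM_2)\le s\sigma^n$. By Lemma \ref{compress},
\[
\tau^n\le2Cs\,n^{4w}\sigma^n
\]
for all large $n$. The constants $C$, $s$ and $w$ do not depend on $n$. Taking $n$-th roots gives $\tau\le\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
The group $G=F\rtimes_f\BZ$ is torsion-free. In the surface case it is the fundamental group of a closed hyperbolic $3$-manifold, by Thurston's theorem, and it acts properly and cocompactly on a CAT(0) cube complex by \cite{BeW}. In the atoroidal case it is hyperbolic by \cite{Bri}, and it has such an action by \cite{HaW}.

The Magnus matrix is supported in $tF$, so Theorem \ref{theorem3} gives $\tau(A_f)=\sigma(A_f)=\sigma(f)$. Now take $n$-th roots in Lemma \ref{dictionary}.
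\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
By the same argument, $\|J_n\|_{C^*(F)}^{1/n}\to\sigma(f)$. Let $b_n$ be the largest $C^*(F)$-norm of an entry of $J_n$. Then $b_n\le\|J_n\|_{C^*(F)}\le Nb_n$, which proves (1).

If $u$ is a unitary representation of $G$, then $\|u(A_f)^n\|=\|u(J_n)\|\le\|J_n\|_{C^*(F)}$. So $\rho(u(A_f))\le\sigma(f)$. Equality holds for the direct sum of the representations $\ell^2(K\backslash G)$. This proves (2).

Enumerating the finite covers gives computable lower bounds converging to $\sigma(f)$. By Lemma \ref{dictionary} and part (1),
\[
\sigma(f)=\inf_n\,(Nb_n)^{1/n}.
\]
Fritz, Netzer and Thom \cite{FNT} give an algorithm, based on semidefinite programming, which produces upper bounds converging to the full $C^*$-norm of any element of the integral group ring of a finitely presented group. Running it on the entries of all the matrices $J_n$ gives upper bounds converging to $\sigma(f)$. We stop when the two bounds are within $\epsilon$. This proves (3).
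\end{proof}

\end{document}
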